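# Localization for arbitrary disorder beyond the Bourgain–Kenig threshold: Dirac, magnetic and lattice Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove band-edge localization for random Dirac operators in dimension $d\ge2$, including gapped graphene, for every nondegenerate compactly supported single-site law, in particular for Bernoulli disorder. The proof is a multiscale analysis that needs no a priori Wegner estimate and is free of the Bourgain–Kenig restriction on the unique continuation exponent. It also applies to magnetic Schrödinger operators and to finite-range lattice operators. On $\mathbb Z^d$ it gives complete localization at large disorder for every compactly supported law with small atoms. In all cases we obtain dynamical localization in expectation with all moments, which is new even for the standard Anderson–Bernoulli model.

## 1. Introduction

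### 1.1. Previous results

Barbaroux, Cornean and Zalczer [BCZ] proved spectral and dynamical localization near the gap edges of randomly perturbed Dirac operators, which model graphene antidot lattices. Their coupling constants must have a bounded density with thin tails at the ends of its support. This excludes the most natural disorder, an impurity that is either present or absent. For continuum Dirac operators, such disorder has to our knowledge been treated only in one and quasi-one dimension [Z, BZ].

For $d\ge2$, the theory of Bernoulli disorder rests on the method of Bourgain and Kenig [BK], who treated $-\Delta+V$ on $\mathbb R^d$. Germinet and Klein [GK] extended it to all nondegenerate compactly supported laws, and Seelmann and Täufer [ST] supplied the initial estimate at internal band edges. The lattice model was treated by Ding and Smart [DS] for $d=2$, by Li and Zhang [LZ] for $d=3$, and recently by Li, Liu and Zhang [LLZ] for all $d$. The method has two limitations.

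1. It needs a unique continuation bound $\exp(-R^\gamma)$ with $\gamma<(1+\sqrt3)/2$. For Dirac operators with bounded matrix potentials the sharp exponent is $2$ [DFR]. Landau Hamiltonians are listed as an open problem in [GK] because of the same restriction.
2. Its probability estimates decay only as a small power of the scale. Thus [GK] and [LLZ] bound $\mathbb E\sup_t\|\langle x\rangle^q e^{-itH}1_I(H)\chi_0\|^s$ only for $s$ below a threshold that tends to $0$ as $q\to\infty$. The density of states obtained in [GK] is only log-Hölder continuous.

At large disorder on $\mathbb Z^d$, the classical proofs need a modulus of continuity for the law [CKM, vDK]. Imbrie [I] treated the uniform law on many equally spaced points, with power-law decay of the mean eigenfunction correlator. Li [L] treated the Bernoulli law on $\mathbb Z^2$ away from exceptional energies.

### 1.2. Results

Let $d\ge2$ and
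$$H_\omega=H_0+\sum_{j\in\mathbb Z^d}\omega_ju_j,\qquad W=\sum_ju_j .$$
The $\omega_j$ are i.i.d. with law $\mu$, where $\{0,1\}\subset\operatorname{supp}\mu\subset[0,1]$. Every nondegenerate compactly supported law has this form after an affine change. We consider three classes, with no periodicity assumed.

**(D)** $H_0=S\mathsf DS+V_0$ on $L^2(\mathbb R^d,\mathbb C^n)$. Here $\mathsf D=\sigma\cdot(-i\nabla)$, the $\sigma_k$ are Hermitian with $\sigma_k\sigma_l+\sigma_l\sigma_k=2\delta_{kl}$, the matrix $S\in W^{1,\infty}$ is uniformly positive, and $V_0$ is bounded and Hermitian.

**(M)** $H_0=\pm(-i\nabla-\mathbf a)^2+V_0$ on $L^2(\mathbb R^d)$. Here $\mathbf a$ is smooth with bounded field $d\mathbf a$, and $V_0$ is bounded and real.

In these two *continuum* classes, $u_j$ is a Hermitian multiplication operator with $c1_{B(y_j,c)}\le u_j\le C1_{B(j,C)}$ for some points $y_j$.

**(L)** $H_0$ is a bounded self-adjoint finite-range operator on $\ell^2(\mathbb Z^d)$, and $u_j$ is the projection on the site $j$. We assume a *cone condition*: there are $\mathbf n\in\mathbb Z^d$ and $c>0$ such that each $j$ has a partner $j^*\ne j$ with $|H_0(j^*,j)|\ge c$, and $j$ is the unique maximizer of $\mathbf n\cdot j'$ on $\{j^*\}\cup\{j':H_0(j^*,j')\ne0\}$. This holds for the Laplacian with any magnetic field, and for every non-diagonal finite-range convolution, plus any bounded potential.

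Let $\chi_x$ be the indicator of the unit cube at $x$. We call $H_\omega$ **strongly localized** on a compact interval $I$ if there are $m,\zeta,C>0$ such that:

(i) Almost surely the spectrum in $I$ is pure point, and its eigenfunctions satisfy $\|\chi_x\psi\|\le C_\psi e^{-m|x|}$.

(ii) In trace norm, $\mathbb E\sup_{|f|\le1}\|\chi_x(f1_I)(H_\omega)\chi_y\|_1\le Ce^{-|x-y|^\zeta}$ for all $x,y$.

(iii) $\mathbb E\operatorname{tr}\chi_x1_{[E-\eta,E+\eta]}(H_\omega)\chi_x\le Ce^{-|\log\eta|^\zeta}$ for all $x$, $E\in I$ and $0<\eta<1$.

By (ii), the moments in limitation 2 are finite for all $q,s>0$.

**Theorem 1 (band edges).** Suppose that an interval $(E_-,E_0)$ contains no spectrum of $H_0+tW$ for any $t\in[0,1]$. Assume one of the following, for some $\nu>0$:

(a) $\sup_x\operatorname{tr}\chi_x1_{[E_0-\epsilon,E_0+\epsilon]}(H_0)\chi_x\le C\epsilon^\nu$ for $0<\epsilon<1$;

(b) the class is (D) or (M), and $\mu([0,t])\le Ct^\nu$;

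(c) the class is (D) and $d\ge3$.

Then $H_\omega$ is strongly localized on $[E_0-\kappa,E_0+\kappa]$ for some $\kappa>0$. All constants depend only on $\mu$, the length of the gap, and the bounds in the hypotheses.

Upper band edges follow by applying this to $-H_\omega=-(H_0+W)+\sum(1-\omega_j)u_j$.

Call a component of $\mathbb R\setminus\bigcup_{t\in[0,1]}\sigma(H_0+tW)$ a *stable gap*. Every gap of $H_0$ longer than $\|W\|$ contains one. In the periodic case with $\operatorname{supp}\mu=[0,1]$, every gap of the almost sure spectrum is stable.

**Corollary 2.** Let $\mu$ be arbitrary, for instance Bernoulli.

1. Let $H_0$ be periodic and $u_j=u(\cdot-j)$. Assume class (D) with $d=n=2$ (graphene) or $d\ge3$, class (M) with $\mathbf a=0$, or class (L). Then every finite endpoint of a stable gap is an edge of the almost sure spectrum, and $H_\omega$ is strongly localized near it.
2. Let $H_0=(-i\nabla-\mathbf a)^2$ with $\|d\mathbf a\|_\infty\le1$. Then $H_\omega$ is strongly localized on $[0,\kappa]$, with $\kappa$ independent of $\mathbf a$. For the Landau Hamiltonian with field $0<B<\kappa$, this interval contains the bottom of the spectrum.

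**Theorem 3 (large disorder).** For each $d$ and $\rho$ there is $p_*>0$ with the following property. Let $T$ be an operator of class (L) with range $\rho$, and let all atoms of $\mu$ have mass less than $p_*$. Then, for all large $\lambda$, the operator $T+\lambda\sum\omega_ju_j$ is strongly localized on an interval containing its whole spectrum.

In particular, Theorem 3 covers every compactly supported law without atoms. Both theorems follow from a general criterion, Theorem 4 below. The positivity of $u_j$ is essential to our proof, so sign-indefinite disorder, such as a random mass, is not covered.

### 1.3. Method

At a fixed energy, the operator has a gap away from a sparse set of bad cells. Around a bad cluster we draw concentric shells and count the solutions that are still decaying at the $i$-th shell. This count cannot increase with $i$. We show that it drops, with a probability that is not too small, each time six more shells are revealed. Once it reaches zero, the cluster can be removed with no loss in the gap.

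The effect of a random variable is compared with the size of the solution in the *following* shells, rather than with its size at the cluster. This is why the unique continuation exponent does not matter.

The hierarchy of resonant regions goes back to Fröhlich and Spencer [FS], and free sites go back to Bourgain [B, BK]. Imbrie [I] removes degeneracies using one influential site per annulus. Liu, Shi and Zhang [LSZ] use a decreasing eigenvalue count in a hierarchical model.

## 2. Deterministic facts

Fix an integer $N_0\ge2$ and cut space into *cells* $N_0(x+[0,1)^d)$, $x\in\mathbb Z^d$. From now on $x,y,z$ label cells and $\chi_x$ is the indicator of a cell. This changes only the constants in (i)–(iii). Distances between labels are in the sup norm. For $X\subset\mathbb Z^d$ put
$$X^s=\{y:\operatorname{dist}(y,X)\le s\},\quad \Lambda_s(x)=\{x\}^s,\quad \partial X=X^1\cap(\mathbb Z^d\setminus X)^1,\quad \|\psi\|_X=\|\chi_X\psi\|.$$
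Let $x_j$ be the cell containing $j$. We take $N_0$ so large that $u_j$ is supported in $\Lambda_1(x_j)$ and, in class (L), the range is at most $N_0$.

Energies lie in a fixed compact interval, and $A=A_\omega=H_\omega-E$. Let $\mathcal D$ be the space of compactly supported functions in the domain of $H_0$; it is a core. We say that $\psi\in\mathcal D$ *solves on $X$* if $A\psi=0$ on $X$. The following facts hold uniformly in $E$ and in $\omega\in[0,1]^{\mathbb Z^d}$.

**(P1)** For finite $X$ there is a function $0\le\theta_X\le1$, equal to $1$ on $X\setminus\partial X$ and to $0$ outside $X\cup\partial X$, such that $[H_0,\theta_X]\psi$ is supported in $\partial X$ and
$$\|[H_0,\theta_X]\psi\|\le\beta\,(\|\psi\|_{\partial X}+\|A\psi\|_{\partial X}).$$
In class (L), take $\theta_X=\chi_X$ and $\beta=2\|H_0\|$. In the continuum, mollify $\chi_X$ at scale $1/4$. The commutator is bounded in class (D), and in class (M) one uses Caccioppoli's inequality.

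**(P2)** For bounded intervals $I'$, $\operatorname{tr}\chi_x1_{I'}(H_\omega)\chi_x\le C_{I'}$.

In class (L), take $C=N_0^d$. In class (M) this follows from the diamagnetic inequality for the heat kernel. For class (D), see the proof of (SGEE) in [BCZ, Theorem 4.1], which does not use periodicity.

**Lemma 2.1.** **(P3)** If $\phi\in\mathcal D$ is supported in $\Lambda_s(x)$, $s\ge1$, then $\|\phi\|\le e^{Cs^5}\|A\phi\|$.

**(P4)** Put $\gamma=2$ in class (D) and $\gamma=4$ in class (M). If $s\ge2$, $|x-x_j|\le s$ and $\tau\ge Cs^\gamma$, then for $\psi\in\mathcal D$,
$$\|\psi\|_x\le s^{C\tau}\big(\|u_j^{1/2}\psi\|+\|A\psi\|_{\Lambda_{Cs}(x)}\big)+e^{-\tau}\|\psi\|_{\Lambda_{Cs}(x)}.$$

*Proof.* In class (L), the cone condition gives, for some integer $h$,
$$|\psi(j)|\le C|A\psi(j^*)|+C\max\{|\psi(j')|:|j'-j|\le C,\ 1\le\mathbf n\cdot(j-j')\le h\}.\tag{2.1}$$
Iterating this $O(s)$ times gives (P3).

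In the continuum we use a standard Carleman argument. Let $\xi$ be the Euclidean coordinate centred at $y_j$, and let $t=\log|\xi|$. Then
$$(\sigma\cdot\xi)(\sigma\cdot\nabla)=\partial_t+\mathsf K,\qquad \mathsf K=\sum_{k<l}\sigma_k\sigma_l(\xi_k\partial_l-\xi_l\partial_k),$$
and $\mathsf K$ is symmetric on the sphere. Expanding the square in $L^2(\mathbb R\times S^{d-1})$ gives $\|(\partial_t+\mathsf K-\varphi')v\|^2\ge\int\varphi''|v|^2$ for real $\varphi(t)$. Choose $\varphi=(\frac{d-1}2-\tau)t+\tau e^t/(20\rho)$. For $v\in H^1$ compactly supported in $0<|\xi|<20\rho$, we obtain
$$\sqrt\tau\,\|\mathsf wv\|\le20\rho\,\|\mathsf w\mathsf Dv\|,\qquad \mathsf w=\big(e^{|\xi|/(20\rho)}/|\xi|\big)^\tau .$$

Suppose that $|\mathsf D\Phi|\le M|\Phi|+|F|$ on $B_{20\rho}$ and $\sqrt\tau\ge40\rho(M+1)$. Apply the inequality to $\Phi$ times a cutoff that equals $1$ for $c/2\le|\xi|\le10\rho$ and vanishes for $|\xi|\le c/4$. The term with $M$ is absorbed, and comparing the values of $\mathsf w$ gives
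$$\|\Phi\|_{B_\rho}\le(C\rho)^\tau\big(\|\Phi\|_{B_{c/2}}+\|F\|_{B_{20\rho}}\big)+C(e/10)^\tau\|\Phi\|_{B_{20\rho}}.$$

In class (D), take $\Phi=S\psi$, $M=C$ and $|F|=C|A\psi|$.

In class (M), pass to the radial gauge, in which $|\mathbf a|\le C|\xi|$. Choose Clifford matrices and a unit spinor $\mathbf e$, and put $\mathsf D_{\mathbf a}=\mathsf D-\sigma\cdot\mathbf a$. The operator $\mathsf D_{\mathbf a}^2-(-i\nabla-\mathbf a)^2$ is bounded. So we may take $\Phi=(\psi\mathbf e,\mathsf D_{\mathbf a}\psi\mathbf e)$, $M=C\rho$ and $|F|=|A\psi|$. Caccioppoli's inequality bounds $\Phi$ by $\psi$ and $A\psi$ on slightly larger balls.

Since $e/10<1/e$, taking $\rho=Cs$ proves (P4). For (P3), choose $j$ with $|x_j-x|=s+2$, so that $u_j\phi=0$. Apply (P4) to each cell of $\Lambda_s(x)$ and absorb the last term. ∎

## 3. The criterion

Let $L_0\in\mathbb N$ and $0<\kappa\le1/3$. For each $j$, fix a partition of $[0,1]$ into finitely many intervals or into singletons. Let $I_j$ be the part containing $\omega_j$, and put $[\omega]=\prod_jI_j$. Call $j$ **free** if $\mu(I_j)>0$ and $\mu(\cdot\,|I_j)$ gives mass at most $1-1/L_0$ to every open interval of length $2\kappa$. Put
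$$\alpha=30(3d+4),\qquad p=\alpha d+1,\qquad g=1+\frac{\kappa^2}{2\beta^2}.$$

A **starting scheme** at energy $E$ consists of such partitions and a random set $Z_0\subset\mathbb Z^d$ with the following properties.

**(S1)** The event $x\in Z_0$ depends only on the $I_j$ with $|x_j-x|\le L_0$, and has probability at most $L_0^{-p}$.

**(S2)** For each class $[\omega]$ there is a bounded self-adjoint multiplication operator $U$, supported in $Z_0$, with $\operatorname{dist}(E,\sigma(H_{\omega'}+U))\ge\kappa$ for all $\omega'\in[\omega]$.

**(S3)** $g^{L_0}\ge1/\kappa$.

**(S4)** In the continuum, every cell contains a free index. In class (L), for every $\omega$, if $x\notin Z_0^1$ and $\psi$ solves on $\Lambda_1(x)$, then
$$\|\psi\|_x\le L_0\max\{|\psi(j)|:j\text{ free},\ |x_j-x|\le1\}.$$

**Theorem 4.** There is $L_*$, independent of $\kappa$ and $\mu$, such that the following holds. If every $E\in I$ has a starting scheme with the same parameters $L_0\ge L_*$ and $\kappa$, then $H_\omega$ is strongly localized on $I$. In class (L), $L_*$ depends only on $d$, $N_0$ and an upper bound for $\beta$.

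The proof occupies Sections 4–6. In class (L), Sections 4 and 5 do not use (P3), which explains the last assertion.

## 4. Removing bad clusters

### 4.1. Construction

Fix $E$ and a starting scheme. At stage $k$ put
$$\ell=L_k,\quad w=\ell^{10},\quad N=w^{3d+3},\quad r=r_k=Nw,\quad R=R_k=r^2,\quad L_{k+1}=r^3=\ell^\alpha,\quad K=\kappa^{-\ell^7}.$$
We take $L_*$ so large that $K$ exceeds each of the finitely many expressions $C(\ell/\kappa)^Ce^{C\ell^6}$ that occur below.

For every $\omega\in[0,1]^{\mathbb Z^d}$ we define *active sets* $Z_0\supset Z_1\supset\cdots$ and *holes* $\emptyset=O_0\subset O_1\subset\cdots$. Write $Z=Z_k$ and $O=O_k$. A *cluster* is a component of $Z$ for the relation $|x-y|\le R$. A cluster $X$ is *small* if $|X|\le\ell^{d+2}$. For a small cluster and $1\le i\le N$, put
$$\Gamma_i=X^{iw}\setminus X^{(i-1)w},\qquad a_i(\psi)=\|\psi\|_{\Gamma_i\setminus O}.$$

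For $i\ge2$, call $\psi$ **$i$-decaying** if it solves on $X^{iw}$ and $a_i(\psi)<a_{i-1}(\psi)$. Let $n_i$ be the supremum of the dimensions of the subspaces of $\mathcal D$ whose nonzero elements are all $i$-decaying.

Given $X$ and $O\cap X^r$, the number $n_i$ depends only on the $\omega_j$ with $x_j\in X^{iw+1}$. It is Borel measurable: after bounding the supports and Sobolev norms of a basis, Rellich's theorem shows that $\{n_i\ge n\}$ is a countable union of closed sets.

Call $X$ *neutral* if it is small and $n_{N-1}=0$. Define
$$Z_{k+1}=Z_k\setminus\bigcup_{X\text{ neutral}}X,\qquad O_{k+1}=O_k\cup\bigcup_{X\text{ neutral}}X^r .$$
Then $Z_0\subset Z_k\cup O_k$. Two further properties follow by induction.

*Locality.* The events $x\in Z_k$ and $x\in O_k$ depend only on the $\omega_j$ with $|x_j-x|\le L_k$. Indeed, one step inspects a distance of at most $R\ell^{d+3}$.

*Unused variables.* Changing $\omega_j$ within $I_j$, for indices with $x_j\notin O_k\cup Z_k^{L_k}$, does not change $Z_h$ or $O_h$ for $h\le k$. Indeed, step $h<k$ uses only $Z_h$, $O_h$ and the variables with $x_j\in Z_h^{r_h}\subset O_k\cup Z_k^{L_k}$.

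### 4.2. Cutoffs that avoid the holes

A step between cells at distance $1$ costs $0$ if one of its endpoints is in $O_k^2$, and costs $1$ otherwise. Let $\varrho_k(x,y)$ be the least cost of a path from $x$ to $y$.

**Lemma 4.1.** $|x-y|\le2\varrho_k(x,y)+L_k$.

*Proof.* We have $\varrho_0(x,y)=|x-y|$. Assume the claim up to stage $k$, and consider a path of $\varrho_{k+1}$-cost $t\le R/4$.

The path meets $X^{r+3}$ for at most one neutral cluster $X$. Otherwise some subpath joins two such sets while avoiding every $X^{r+2}$. Its $\varrho_k$-cost is then at most $t$, so its displacement is at most $R/2+\ell<R-2r-6$. This is impossible.

Every step that became cheaper has both endpoints in a cube $\Lambda_{r+3}(z)$ with $z\in X$. Follow the path and, on meeting such a cube, go straight to the last point of the path in it. Each cube is used at most once, so the new path has $\varrho_k$-cost at most $t+3r\ell^{d+2}$.

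A general optimal path splits into at most $1+8\varrho_{k+1}/R$ pieces of cost at most $R/4$. Hence $\varrho_k\le(1+1/L_k)\varrho_{k+1}+R_k$. Iterating gives $\varrho_0\le2\varrho_{k+1}+2\sum_{h\le k}R_h$, which proves the claim. ∎

For finite nonempty $Y$, put $Y_t=\{y:\varrho_k(y,Y)\le t\}$. Every point of $\partial Y_{t+1}$ is an endpoint of a step of cost $1$. Therefore
$$Y_t\subset Y^{2t+\ell},\qquad \partial Y_{t+1}\subset Y_{t+2}\setminus(Y_t\cup O^2).\tag{4.1}$$
Put $\Theta_Y=\theta_{Y_1}$ and call $\partial Y_1$ its *layer*. Then $\Theta_Y=1$ on $Y$, it vanishes outside $Y^{2\ell}$, and its layer is a nonempty subset of $Y^{2\ell}\setminus(Y\cup O^2)$.

### 4.3. The gap survives

**Lemma 4.2.** Let $Q=0$, or let $Q=tu_j$ with $t>0$, $\omega\pm te_j\in[\omega]$ and $x_j\notin O_k^1$. Suppose that $\phi\in\mathcal D$ vanishes on $Z_k$ and that $A_\omega\phi=Qv+f$, with $f=0$ on $O_k$. Then
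$$\langle\phi,Q\phi\rangle+\kappa\|\phi\|^2_{\mathbb Z^d\setminus O_k}\le\langle v,Qv\rangle+\kappa^{-1}\|f\|^2 .$$

**Lemma 4.3.** Let $Y$ be finite, $s\ge10\ell$ and $Y^s\cap Z=\emptyset$. If $A\phi=0$ on $O\cap Y^s$, then
$$\|\phi\|_{Y\setminus O}\le g^{-s/10}\|\phi\|_{Y^s\setminus O}+C\kappa^{-1}\|A\phi\|_{Y^s}.$$

By (S3), $g^{-w/10}\le K^{-21}$. So if $2\le i<N$ and $\psi$ solves on $X^{(i+1)w}$, Lemma 4.3 with $Y=\Gamma_i$ and $s=w$ gives
$$a_i(\psi)\le K^{-20}\max\{a_{i-1}(\psi),a_{i+1}(\psi)\}.\tag{4.2}$$

We prove both lemmas by one induction.

*Lemma 4.2 at stage $0$.* Put $\tilde A=A_\omega+U$ and $B=Q+\kappa$. By (S2), $\tilde A+\tau B$ is invertible for $-1<\tau<1$. Hence the self-adjoint operator $B^{1/2}\tilde A^{-1}B^{1/2}$ has norm at most $1$. Since $U\phi=0$,
$$\langle\phi,B\phi\rangle\le\|B^{-1/2}(Qv+f)\|^2\le\langle v,Qv\rangle+\kappa^{-1}\|f\|^2 .$$
The last step is the Cauchy–Schwarz inequality.

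*Lemma 4.2 implies Lemma 4.3 at the same stage.* Put $m_t=\|\phi\|^2_{Y_t\setminus O}$ and $m_*=2(1+\beta)^2\kappa^{-2}\|A\phi\|^2_{Y^s}$. When $Y_{t+2}\subset Y^s$, apply Lemma 4.2 with $Q=0$ to $\theta_{Y_{t+1}}\phi$. By (P1) and (4.1),
$$\kappa^2m_t\le2\beta^2(m_{t+2}-m_t)+\kappa^2m_* .$$
Equivalently, $g(m_t-m_*)\le m_{t+2}-m_*$. Iterate this $\lfloor(s-\ell)/4\rfloor\ge s/5$ times.

*From stage $k$ to stage $k+1$.* Let $\phi$ satisfy the hypotheses of Lemma 4.2 at stage $k+1$, and let $X$ be a neutral cluster of stage $k$. Then $\phi$ solves on $X^r$. Since $n_{N-1}=0$, we have $a_{N-2}(\phi)\le a_{N-1}(\phi)$. So (4.2) gives $a_{N-1}(\phi)\le K^{-20}a_N(\phi)$.

Let $\theta^X=\Theta_{X^{(N-2)w}}$. The function $f_X=A\theta^X\phi=[H_0,\theta^X]\phi$ is supported in $\Gamma_{N-1}\setminus O_k$, and
$$\|f_X\|\le\beta a_{N-1}(\phi)\le\kappa a_N(\phi).$$

The function $\phi'=\phi-\sum_X\theta^X\phi$ vanishes on $Z_k$; the sum is finite. It equals $\phi$ outside $O_{k+1}$ and on each outermost shell $\Gamma_N$. Moreover $A\phi'=Qv+f-\sum f_X$, where $f$ and the $f_X$ have disjoint supports. Lemma 4.2 at stage $k$ gives
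$$\langle\phi,Q\phi\rangle+\kappa\|\phi\|^2_{\mathbb Z^d\setminus O_{k+1}}+\kappa\sum_Xa_N(\phi)^2\le\langle v,Qv\rangle+\kappa^{-1}\|f\|^2+\kappa^{-1}\sum_X\|f_X\|^2 .$$
The last term on the left absorbs the last term on the right. ∎

## 5. Randomness destroys decaying solutions

Fix a stage and a small cluster $X$. If $\psi$ is $i$-decaying, downward induction in (4.2) gives
$$0<a_t(\psi)\le K^{-20}a_{t-1}(\psi)\qquad(2\le t<i).\tag{5.1}$$
In particular, $n_i$ is nonincreasing in $i$.

The count starts at a polynomial size. If $\psi$ is $3$-decaying, then $\phi=\Theta_{X^{2w}}\psi$ satisfies $\|A\phi\|\le\beta a_3(\psi)<\beta\|\phi\|$. So $\phi\neq0$ and $\|1_{[-2\beta,2\beta]}(A)\phi\|^2\ge\frac34\|\phi\|^2$. As $\phi$ is supported in $X^{3w}$, (P2) gives
$$n_3\le C|X^{3w}|\le w^{2d}.\tag{5.2}$$

Let $J$ be the set of free $j$ with $x_j\in X^r\setminus(X^w\cup O^1)$. These variables are unused, so changing them within $\prod_{j\in J}I_j$ changes none of $Z$, $O$, $X$, $J$. We may therefore condition on the pair $(X,J)$, which takes countably many values, on all the $I_j$, and on the variables outside $J$. The $\omega_j$ with $j\in J$ are then independent, with laws $\mu(\cdot\,|I_j)$.

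For $3\le i\le N-7$, put
$$J_i=\{j\in J:(i+1)w+1<\operatorname{dist}(x_j,X)\le(i+6)w+1\}.$$
For $j\in J_i$, the potential $u_j$ vanishes on $O\cup X^{(i+1)w}$. In particular, $n_3,\dots,n_i$ do not depend on these variables.

**Lemma 5.1 (main lemma).** Fix all variables outside $J_i$, and suppose that $n_i\ge1$. Then $n_{i+6}<n_i$ with probability at least $w^{-d-1}$.

*Proof.* Put $n=n_i$. Let $\mathcal A$ be the set of configurations with $n_{i+6}=n$, and assume it is nonempty. For $\omega\in\mathcal A$, choose an $n$-dimensional space $\mathcal V(\omega)$ whose nonzero elements are $(i+6)$-decaying. Put
$$\Omega=X^{(i+6)w},\qquad b_j(\psi)=\|u_j^{1/2}\psi\|_\Omega,\qquad b(\psi)=\max_{j\in J_i}b_j(\psi).$$

**Step 1: the free sites see every decaying solution.** We claim that every nonzero $\psi\in\mathcal V(\omega)$ satisfies $a_{i+3}(\psi)\le Kb(\psi)$. By (5.1), this implies
$$b(\psi)>0,\qquad a_t(\psi)\le K^{-19}b(\psi)\quad(i+4\le t\le i+6).\tag{5.3}$$

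In class (L), apply Lemma 4.2 to $\Theta_{\Gamma_{i+3}}\psi$. It bounds $\kappa a_{i+3}(\psi)$ by $\beta$ times the norm of $\psi$ on the layer. The layer avoids $O^2\cup Z^1\supset Z_0^1$, and all free indices within one cell of it belong to $J_i$. So (S4) proves the claim.

In the continuum, fix $b'>b(\psi)$. For $0\le t\le\ell^2$, put
$$M_t=\max\{\|\psi\|_x:\operatorname{dist}(x,\Gamma_{i+3})\le t\ell^2\},\qquad q_t=\log^+(M_t/b').$$
For each such $x$, the layer of $\Theta_{\{x\}}$ provides an index $j\in J_i$ with $|x_j-x|\le2\ell$. So (P4) gives
$$M_t\le(2\ell)^{C\tau}b'+\ell^de^{-\tau}M_{t+1}\qquad(\tau\ge C\ell^4).$$
Choosing $\tau=C\ell^4+q_{t+1}/\ell$ yields $q_t\le\ell^5+(1-1/\ell)q_{t+1}$. Hence $q_0\le\ell^6+e^{-\ell}q_{\ell^2}$.

On the other hand, (P3) applied to $\Theta_{X^{(i+4)w}}\psi$, together with (5.1), gives
$$M_{\ell^2}\le e^{CL_{k+1}^5}\beta a_{i+5}(\psi)\le e^{L_{k+1}^6}M_0 .$$
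Thus $q_{\ell^2}\le q_0+\ell^{6\alpha}$, and so $q_0\le2\ell^6$. Letting $b'\downarrow b(\psi)$ proves the claim.

**Step 2: matching solutions for two configurations.** Let $\omega,\omega'\in\mathcal A$, and let $\psi\in\mathcal V(\omega)$ satisfy $b(\psi)=1$. We claim that there is a nonzero $\psi'\in\mathcal V(\omega')$ such that $\phi=\psi'-\psi$ satisfies
$$\|\phi\|_{\Omega\setminus(X^{(i-1)w}\cup O)}\le K,\qquad b(\psi')\le K,\qquad a_i(\phi)\le K^{-19}.\tag{5.4}$$

If $\psi\in\mathcal V(\omega')$, take $\psi'=\psi$. Otherwise $\mathcal V(\omega')+\mathbb C\psi$ has dimension $n+1$ and consists of solutions of the same equation on $X^{(i+1)w}$. By the definition of $n_i$, it contains some $\phi\ne0$ with $a_{i-1}(\phi)\le a_i(\phi)$. By (5.1), $\phi$ lies neither in $\mathcal V(\omega')$ nor in $\mathbb C\psi$. After scaling, $\phi=\psi'-\psi$ with $\psi'\ne0$.

On $\Omega$ we have
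$$A_{\omega'}\phi=\sum_{j\in J_i}(\omega_j-\omega_j')u_j\psi,\qquad A_\omega\phi=\sum_{j\in J_i}(\omega_j-\omega'_j)u_j\psi' .\tag{5.5}$$
Let $M=\max_{i\le t\le i+5}a_t(\phi)$. Then $a_{i-1}(\phi)\le M$, and by (5.3),
$$a_{i+6}(\phi)\le a_{i+5}(\psi')+1\le M+2 .$$
Lemma 4.3 and the first equation in (5.5) give
$$M\le3K^{-21}(M+2)+C\kappa^{-1}|J_i| .$$
So $M\le C\kappa^{-1}|J_i|$, which gives the first two bounds in (5.4). The third follows from (4.2) and $a_{i-1}(\phi)\le a_i(\phi)$.

**Step 3: an influential site lies in a small fixed set.** Fix $\omega_*\in\mathcal A$, $\psi_*\in\mathcal V(\omega_*)$ and $j_*\in J_i$ with $b_{j_*}(\psi_*)=b(\psi_*)=1$. By (5.3), $x_{j_*}\in X^{(i+3)w+1}$. Put
$$J_*=\{j\in J_i:|x_j-x_{j_*}|\le w+2\},\qquad\text{so that }|J_*|\le Cw^d .$$
For $j\in J_*$, the potential $u_j$ is supported in $X^{(i+5)w}\setminus X^{(i+1)w}$.

We claim that for every $\omega\in\mathcal A$ there are $\psi\in\mathcal V(\omega)$ and $j\in J_*$ with
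$$b(\psi)=1,\qquad b_j(\psi)\ge K^{-2}.\tag{5.6}$$
Indeed, use Step 2 to match $\psi_*$ with some $\psi\in\mathcal V(\omega)$. Apply Lemma 4.3 for $A_{\omega_*}$ to $\psi-\psi_*$, with $Y=\Lambda_1(x_{j_*})$ and $s=w$. By (5.4) and the second equation in (5.5),
$$1\le b_{j_*}(\psi)+C\|\psi-\psi_*\|_Y\le CK^{-20}+C\kappa^{-1}\sum_{j\in J_*}b_j(\psi).$$
So $b_j(\psi)\ge1/K$ for some $j\in J_*$, while $b(\psi)\le K$. Normalizing gives (5.6).

**Step 4: changing that site forces a drop.** Let $\omega,\psi,j$ be as in (5.6). Let $\omega'\in[\omega]$ differ from $\omega$ only at $j$, with $|\omega'_j-\omega_j|\ge\kappa$. We claim that $\omega'\notin\mathcal A$.

Suppose otherwise, and take $\psi'$ and $\phi$ from Step 2. By (5.3) and (5.4), both $a_{i+6}(\psi)$ and $a_{i+6}(\psi')$ are at most $K^{-18}$. Put
$$Q=\tfrac12|\omega'_j-\omega_j|u_j,\qquad\theta=\Theta_{X^{(i+5)w}},\qquad\theta'=\Theta_{X^{(i-1)w}} .$$
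The layers of $\theta$ and $\theta'$ lie in $\Gamma_{i+6}\setminus O$ and $\Gamma_i\setminus O$ respectively. Since $A_{\omega'}$ is symmetric,
$$0=\langle\theta\psi,A_{\omega'}\psi'\rangle=\pm2\langle Q\psi,\psi'\rangle+\langle[H_0,\theta]\psi,\psi'\rangle .$$
Hence $|\langle\psi,Q\psi'\rangle|\le\beta K^{-36}$.

Now let $\bar\omega=(\omega+\omega')/2$ and $\tilde\phi=(\theta-\theta')\phi$. The function $\tilde\phi$ vanishes on $Z$ and equals $\phi$ on the support of $Q$. Also
$$A_{\bar\omega}\tilde\phi=\mp Q(\psi+\psi')+f,\qquad f=[H_0,\theta-\theta']\phi .$$
Here $f=0$ on $O$, and $\|f\|\le\beta(a_{i+6}(\phi)+a_i(\phi))\le K^{-17}$. Lemma 4.2 for $\bar\omega$ gives
$$\kappa\|\tilde\phi\|^2_{\mathbb Z^d\setminus O}\le4\operatorname{Re}\langle\psi,Q\psi'\rangle+\kappa^{-1}K^{-34}.$$
So $\|\tilde\phi\|_{\mathbb Z^d\setminus O}\le K^{-16}$, and therefore
$$\langle\psi,Q\psi\rangle\le|\langle\psi,Q\psi'\rangle|+|\langle Q\psi,\tilde\phi\rangle|\le K^{-15}.$$
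But (5.6) gives $\langle\psi,Q\psi\rangle\ge\frac\kappa2K^{-4}$, a contradiction.

**Step 5: conclusion.** Let $\omega^{(j)}$ be $\omega$ with $\omega_j$ resampled from $\mu(\cdot\,|I_j)$. It has the same law as $\omega$. Resampling a free variable moves it by at least $\kappa$ with probability at least $1/L_0$. By Steps 3 and 4,
$$\frac{\mathbb P(\mathcal A)}{L_0}\le\sum_{j\in J_*}\mathbb P(\omega\in\mathcal A,\ \omega^{(j)}\notin\mathcal A)\le|J_*|\,(1-\mathbb P(\mathcal A)).$$
Thus $1-\mathbb P(\mathcal A)\ge(1+L_0|J_*|)^{-1}\ge w^{-d-1}$. ∎

**Proposition 5.2.** For all $k\ge0$ and all $x$, $\mathbb P(x\in Z_{k+1})\le e^{-L_k}\le L_{k+1}^{-p}$.

*Proof.* Assume that $\mathbb P(y\in Z_k)\le\ell^{-p}$ for all $y$. For $k=0$ this is (S1).

Suppose the cluster of $x$ is not small. Then it has $\ell^{d+2}$ points within distance $R\ell^{d+2}$ of $x$, and $\ell$ of them are pairwise more than $2\ell$ apart. By locality, this has probability at most $(L_{k+1}^d\ell^{-p})^\ell=\ell^{-\ell}$.

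Suppose the cluster is small, and condition as above. Divide the steps $3\to9\to15\to\cdots$ into $w^{2d}$ batches of $w^{d+2}$ steps each. They all end before $N-1$. If $n_{N-1}>0$, then by (5.2) the count is constant and positive throughout some batch. By Lemma 5.1 and successive conditioning, this has probability at most
$$w^{2d}(1-w^{-d-1})^{w^{d+2}}\le w^{2d}e^{-w}.$$
The two bounds add up to at most $e^{-\ell}$. ∎

## 6. Proof of Theorem 4

### 6.1. Fixed energy

Call $x$ **$(E,L)$-regular** if, for all $\psi\in\mathcal D$,
$$\|\psi\|_x\le e^{-mL}\|\psi\|_{\Lambda_L(x)}+e^{\sqrt L}\|(H_\omega-E)\psi\|_{\Lambda_L(x)}.\tag{6.1}$$
This event depends only on the $\omega_j$ with $|x_j-x|\le L+1$.

**Proposition 6.1.** There are $m\in(0,1]$ and $\zeta>0$ such that, for large $L$ and all $E\in I$, each $x$ is $(E,L)$-regular with probability at least $1-e^{-L^\zeta}$.

*Proof.* Let $k$ be largest with $\ell=L_k\le L^{1/20}$. By Proposition 5.2, $Z_k\cap\Lambda_L(x)=\emptyset$ except with probability $(3L)^d\exp(-L^{1/(20\alpha^2)})$. Assume this, and let $\Xi=e^{C(3\ell)^5}\le e^{C'L^{1/4}}$.

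Put $f=A\psi$. We first move the source out of the holes. Let $y\in\Lambda_{L/2}(x)$. By (P3), the functional $A\phi\mapsto\langle\chi_yf,\phi\rangle$, defined for $\phi\in\mathcal D$ supported in $\Lambda_{3\ell}(y)$, has norm at most $\Xi\|f\|_y$. So there is $v_y$ with $\|v_y\|\le\Xi\|f\|_y$ and $Av_y=\chi_yf$ weakly in $\Lambda_{3\ell}(y)$.

By interior regularity, $\phi_y=\Theta_{\{y\}}v_y$ lies in $\mathcal D$. The function $A\phi_y-\chi_yf$ vanishes on $O$ and has norm at most $\beta\Xi\|f\|_y$. Hence $\psi'=\psi-\sum_y\phi_y$ satisfies $A\psi'=0$ on $O\cap\Lambda_{L/2}(x)$, and
$$\|\psi-\psi'\|+\|A\psi'\|_{\Lambda_{L/2}(x)}\le CL^d\,\Xi\|f\|_{\Lambda_L(x)}.$$

Let $Y=\Lambda_{2\ell}(x)$. Applying (P3) to $\Theta_{\{x\}}\psi'$ gives $\|\psi'\|_x\le C\Xi(\|\psi'\|_{Y\setminus O}+\|A\psi'\|_Y)$. Lemma 4.3 with $s=\lfloor L/4\rfloor$ now yields
$$\|\psi\|_x\le C\Xi g^{-L/50}\|\psi\|_{\Lambda_L(x)}+CL^d\,\Xi^2\|f\|_{\Lambda_L(x)},$$
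which implies (6.1). ∎

To prove (iii), take $L=\lceil|\log\eta|\rceil$. Square (6.1) and sum over an orthonormal basis of the range of $1_{[E-\eta,E+\eta]}(H_\omega)$. By (P2), on the regular event the trace in (iii) is at most $CL^d(e^{-2mL}+\eta^2e^{2\sqrt L})$. Off that event it is at most $C$. This gives (iii), with a smaller $\zeta$.

### 6.2. All energies

The next step is an energy reduction in the spirit of [BK].

**Proposition 6.2.** For each $x$ and all large $L$, the following holds with probability at least $1-\exp(-L^{\zeta/5})$. Put $s=\lfloor L^{1/4}\rfloor$. For every $E\in I$ and every locally square integrable solution of $H_\omega\psi=E\psi$ with $\|\psi\|_{\Lambda_{7L}(x)}\le1$, either $\|\psi\|_x\le e^{-s}$, or
$$\|\psi\|_y\le e^{-mL/2}\quad\text{whenever }3L\le|y-x|\le5L .$$

*Proof.* Let $\eta=e^{-2ms}$, and let $\mathcal N$ be a maximal $\eta$-separated subset of $I$. Call $E'\in\mathcal N$ *marked* if some $\phi\in\mathcal D$ supported in $\Lambda_L(x)$ satisfies $\|(H_\omega-E')\phi\|<2\eta\|\phi\|$.

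Such a $\phi$ has at least $3/4$ of its spectral mass within $4\eta$ of $E'$. So by (P2), at most $CL^d$ energies are marked. Marking depends only on the variables with $|x_j-x|\le L+1$.

We impose two events.

1. For each $E'\in\mathcal N$, the cube $\Lambda_L(x)$ does not contain $s$ points that are pairwise more than $3s$ apart and all fail to be $(E',s)$-regular. This event fails with probability at most $Ce^{2s}((3L)^de^{-s^\zeta})^s$.
2. For each marked $E'$, all $y$ with $2L\le|y-x|\le6L$ are $(E',s)$-regular. By independence, this event fails with probability at most $CL^{2d}e^{-s^\zeta}$.

Given $E$ and $\psi$, choose $E'\in\mathcal N$ with $|E-E'|\le\eta$. At an $(E',s)$-regular point, (6.1) gives $\|\psi\|_y\le e^{-ms/2}\max_{z\in\Lambda_s(y)}\|\psi\|_z$. By iteration,
$$\|\psi\|_y\le e^{-mt/2}\quad\text{if }\Lambda_t(y)\subset\Lambda_{6L}(x)\text{ consists of regular points.}\tag{6.2}$$

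By event 1, fewer than $s$ cubes of radius $3s$ cover the irregular points of $\Lambda_L(x)$. Since $L\ge s^4$, there is an integer $\rho\in[s^2+2,L-s^2-2]$ such that all $y$ with $\big||y-x|-\rho\big|\le s^2+1$ are regular. By (6.2) and (P1),
$$\|(H_\omega-E)\theta_{\Lambda_\rho(x)}\psi\|\le CL^de^{-ms^2/2}<\eta e^{-s}.$$
If $\|\psi\|_x>e^{-s}$, it follows that $E'$ is marked. Event 2 and (6.2) with $t=L$ finish the proof. ∎

We conclude with the standard generalized eigenfunction expansion (see [KKS]). Put $T_x=\sum_y(1+|y-x|)^d\chi_y$. By (P2), the measure $\mathfrak m(B)=\operatorname{tr}T_x^{-1}1_B(H_\omega)T_x^{-1}$ satisfies $\mathfrak m(I)\le C$. It has the same null sets as the spectral measure. The Radon–Nikodym theorem gives
$$\chi_x(f1_I)(H_\omega)\chi_y=\int_If(E)\sum_n|\chi_x\psi_{n,E}\rangle\langle\chi_y\psi_{n,E}|\,d\mathfrak m(E).$$
Here, for $\mathfrak m$-almost every $E$, the $\psi_{n,E}$ solve $H_\omega\psi=E\psi$ and $\sum_n\|T_x^{-1}\psi_{n,E}\|^2=1$.

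By the Borel–Cantelli lemma, almost surely Proposition 6.2 applies to every $x$ for all large $L$. For a polynomially bounded solution with $\|\psi\|_x\ne0$, the first alternative eventually fails. So the solution decays exponentially, at a deterministic rate. Hence $\mathfrak m$-almost every $E\in I$ is an eigenvalue, which proves (i).

For (ii), take $L=\lfloor|x-y|/4\rfloor$. On the event of Proposition 6.2, every solution satisfies
$$\|\psi\|_x\|\psi\|_y\le e^{-s}\|\psi\|^2_{\Lambda_{7L}(x)}\le CL^{2d}e^{-s}\|T_x^{-1}\psi\|^2 .$$
So the trace norm in (ii) is at most $CL^{2d}e^{-s}$ on this event. Off it, the trace norm is at most $C$ by (P2). This proves (ii), and Theorem 4 follows. ∎

## 7. Starting schemes

### 7.1. Proof of Theorem 3

Rescale to $H_0=T/\lambda$, and take $I=[-1,2]$ and $N_0=\max(2,\rho)$. For large $\lambda$ we have $\beta=2\|T\|/\lambda\le1$. Fix $L_0\ge\max(L_*,N_0^d)$, and define $p_*$ by $5N_0^dp_*=L_0^{-p}$. Choose $\kappa\le1/3$ so that every open interval of length $4\kappa$ has $\mu$-mass at most $p_*$.

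For $E\in I$, partition $[0,1]$ into its parts below, inside and above $(E-2\kappa,E+2\kappa)$. Call $j$ *bad* if $I_j$ is the middle part or if $\mu(I_j)<2p_*$. This has probability at most $5p_*$, and all other sites are free. Let $Z_0$ be the set of cells containing a bad site. Then (S1) and (S4) hold.

Let $U=3$ on the bad sites and $U=0$ elsewhere. For $\omega'\in[\omega]$ we have $|\omega_j'+U(j)-E|\ge2\kappa$ at every site. So (S2) holds once $\|T\|/\lambda\le\kappa$. Finally, (S3) holds for large $\lambda$, because $\beta\to0$. Theorem 4 applies. ∎

### 7.2. Proof of Theorem 1

**Free sites.** Let $F=\{j:\lfloor\mathbf n\cdot j/h\rfloor\text{ is even}\}$. In class (L), $h$ is as in (2.1); in the continuum, take $\mathbf n=e_1$ and $h=1$. Use the trivial partition for $j\in F$, and singletons otherwise. For small $\kappa$ and large $L_0$, the free indices are exactly those in $F$. Put
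$$A_0=H_0-E_0,\qquad W'=\sum_{j\notin F}u_j,\qquad V=\sum_{j\notin F}\omega_ju_j .$$

In class (L), at most $h$ iterations of (2.1) lead from any site into $F$, and likewise into its complement. For $N_0$ large, this gives (S4) and
$$\|\phi\|^2\le C\big(\langle\phi,W'\phi\rangle+\|A_0\phi\|^2\big)\qquad(\phi\in\mathcal D).\tag{7.1}$$

In the continuum, (S4) is clear. Suppose that every cell meeting $\operatorname{supp}\phi$ is within distance $s\ge2$ of some $x_j$ with $j\in\mathcal J$. Squaring and summing (P4), and absorbing the last term, gives
$$\|\phi\|^2\le e^{Cs^\gamma\log s}\Big(\sum_{j\in\mathcal J}\langle\phi,u_j\phi\rangle+\|A_0\phi\|^2\Big).\tag{7.2}$$
In particular, (7.1) holds here too.

**Good boxes.** Let $\epsilon$ be small and $L=\lceil\epsilon^{-2}\rceil$. Call $z\in L\mathbb Z^d$ *good* if
$$\epsilon^3\|\phi\|^2\le\langle\phi,V\phi\rangle+\|A_0\phi\|^2\quad\text{for all }\phi\in\mathcal D\text{ supported in }\Lambda_L(z).\tag{7.3}$$
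We claim that $z$ is bad with probability $O(\epsilon^q)$ for every $q$.

*Case (b).* Use (7.2) with $\mathcal J=\{j\notin F:\omega_j>\epsilon^2\}$ and a large fixed $s$. Its hypothesis fails with probability at most $CL^d(C\epsilon^{2\nu})^{s^d}$.

*Case (c).* We follow the idea of [ST]. Use $\mathcal J=\{j\notin F:\omega_j\ge1/2\}$ and $s=|\log\epsilon|^{2/5}$. Since $\gamma=2$, the constant in (7.2) is at most $1/\epsilon$. Its hypothesis fails with probability at most $CL^d\exp(-c|\log\epsilon|^{6/5})$.

*Case (a).* Let $P=1_{[-\epsilon,\epsilon]}(A_0)$ and $\Delta=\sum(\omega_j-\mathbb E\omega_j)u_j$, where the sum runs over $j\notin F$ with $x_j\in\Lambda_{L+1}(z)$.

If a unit vector $\phi$ violates (7.3), then $\|(1-P)\phi\|\le\epsilon^{1/2}$. By (7.1) and $\mathbb E\omega_j>0$, we also have $|\langle\phi,\Delta\phi\rangle|\ge c$. Hence $\|P\Delta P\|\ge c/2$.

The operators $X_j=Pu_jP\ge0$ satisfy $\operatorname{tr}X_j\le C\epsilon^\nu$ and $\|\sum X_j\|\le C$. The noncommutative Khintchine inequality [LP], also used for random Schrödinger operators in [BDH], states that
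$$\mathbb E\operatorname{tr}\Big(\sum\varepsilon_jX_j\Big)^{2q}\le C_q\operatorname{tr}\Big(\sum X_j^2\Big)^q$$
for self-adjoint $X_j$ and independent random signs $\varepsilon_j$. By symmetrization and $X_j^2\le C\epsilon^\nu X_j$, we get $\mathbb E\operatorname{tr}(P\Delta P)^{2q}\le C_qL^d\epsilon^{\nu q}$. Markov's inequality proves the claim.

**The gap.** Let $Z_0=\bigcup_{z\text{ bad}}\Lambda_{L+2}(z)$. Let $U=\sum(1-\omega_j)u_j$, summed over the $j\notin F$ with $x_j\in\bigcup_{z\text{ bad}}\Lambda_{L+1}(z)$.

For $\omega'\in[\omega]$, write $H_{\omega'}+U=H_0+V'$. Then $V\le V'\le W$, and $V'\ge W'$ on the bad boxes. By (7.1), inequality (7.3) holds for *every* $z$ with $V'$ in place of $V$.

Take a smooth partition $\sum\eta_z^2=1$ at scale $L$, with $\eta_z$ supported in $\Lambda_L(z)$. In all three classes,
$$\sum_z\|[H_0,\eta_z]\psi\|^2\le CL^{-2}(\|\psi\|^2+\|A_0\psi\|^2).$$
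Summing (7.3) over the functions $\eta_z\psi$ therefore gives, on the domain of $H_0$,
$$\tfrac12\epsilon^3\|\psi\|^2\le\langle\psi,V'\psi\rangle+3\|A_0\psi\|^2 .\tag{7.4}$$

For $E\in(E_-,E_0)$, put $B(E)=W^{1/2}(H_0-E)^{-1}W^{1/2}$. By hypothesis, $1+tB(E)$ is invertible for $t\in[0,1]$. So at a fixed interior point $E_1$ of the gap, $B(E_1)\ge-1+c_0$ with $c_0\in(0,1]$. The identity $(1+B(E))^{-1}=1-W^{1/2}(H_0+W-E)^{-1}W^{1/2}$ bounds $c_0$ below in terms of $\|W\|$ and the length of the gap.

Now $B(E)$ increases with $E$, and $V'^{1/2}$ is a contraction times $W^{1/2}$. Hence
$$V'^{1/2}(H_0-E)^{-1}V'^{1/2}\ge-1+c_0\qquad(E_1\le E<E_0,\ \ 0\le V'\le W).\tag{7.5}$$

Put $\delta=\epsilon^4$, and suppose that $H_0+V'$ has spectrum within $\delta$ of $E_0$. Choose a unit vector $\psi$ with $\|(A_0+V')\psi\|\le2\delta$. Let $G=(A_0+\delta)^{-1}$ and $f=(A_0+\delta+V')\psi$. Then $\|G\|\le1/\delta$ and $\|f\|\le3\delta$. By (7.5),
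$$c_0\langle\psi,V'\psi\rangle\le\langle\psi,V'\psi\rangle+\langle V'\psi,GV'\psi\rangle=\langle f,Gf\rangle-\langle\psi,f\rangle\le12\delta .$$
It follows that $\|A_0\psi\|^2\le C\delta$ as well. This contradicts (7.4) for small $\epsilon$.

So (S2) holds with $\kappa=\epsilon^4/2$ whenever $|E-E_0|\le\kappa$. With $L_0=\lceil\epsilon^{-9}\rceil$ and $\epsilon$ small, (S1) and (S3) hold too. Theorem 4 completes the proof. ∎

### 7.3. Proof of Corollary 2

**Part 1.** By reflection it suffices to treat the right endpoint $E_0$ of a stable gap. By (7.5), in which $E_1$ is arbitrary, no $H_\omega$ has spectrum in the gap. Also $E_0\in\sigma(H_0)$, since otherwise (7.5) would extend to $E_0$ and put it inside the gap. As $0\in\operatorname{supp}\mu$, the usual Weyl sequence argument puts $E_0$ in the almost sure spectrum.

Class (D) with $d\ge3$ is case (c). In the remaining cases $H_0$ has no eigenvalues:

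- For $d=n=2$, Danilov [D] proved that $\mathsf D$ plus a bounded periodic matrix potential has no eigenvalues. Apply this to $\mathsf D+S^{-1}(V_0-E)S^{-1}$.
- For periodic Schrödinger operators, this is Thomas's theorem [T].
- In class (L), an eigenvalue makes the Floquet determinant vanish identically. A null vector with Laurent polynomial entries then gives a finitely supported eigenfunction, contradicting (P3).

Near any quasimomentum $k_0$, let $\mathfrak d(k)$ be the product of $E_n(k)-E_0$ over the Floquet eigenvalues that equal $E_0$ at $k_0$. This function is real analytic. It is not identically zero, because $E_0$ is not an eigenvalue of $H_0$. By the Weierstrass preparation theorem, the set $\{|\mathfrak d|\le C\epsilon\}$ has measure $O(\epsilon^\nu)$ near $k_0$, for some $\nu>0$. Compactness of the Brillouin zone gives (a).

**Part 2.** Take $E_0=0$ and $E_-=-\infty$. The diamagnetic inequality gives
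$$\operatorname{tr}\chi_x1_{[0,\epsilon]}(H_0)\chi_x\le e\operatorname{tr}\chi_xe^{-H_0/\epsilon}\chi_x\le C\epsilon^{d/2},$$
uniformly in $\mathbf a$. So (a) holds with uniform constants. For the Landau Hamiltonian, $H_\omega\ge B$, and $B$ is in the almost sure spectrum by the Weyl sequence argument with magnetic translations. ∎
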